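\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Excursion-valued limits of down-up chains]{Excursion-valued limits of down-up chains\\ and the motion of their branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the $(\alpha,\gamma)$ down-up chain on multifurcating trees a left-to-right order. We show that, in stationarity, its height function converges uniformly and as a process to a continuous Markov process of excursions. This lifts the Aldous diffusion to a reversible evolution of the Brownian excursion, and gives such an evolution for the height process of every stable tree. We then determine how distances move. Over short times, the heights of the branch points form a Gaussian field that is Brownian along the tree and fractional Brownian of index $\gamma/2$ in time. In particular they are not semimartingales. In the Brownian case we diagonalize the process. Its nonzero eigenvalues are $k(k-\frac32)$, where $k$ is an integer at least $4$ or a half-integer at least $\frac{11}2$.
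\end{abstract}

\maketitle

\section{Introduction}

Consider rooted trees with $n$ unlabelled leaves, in which the root has one child and every branch point has at least two. Fix $0<\gamma\le\alpha<1$. The $(\alpha,\gamma)$-growth rule of Chen, Ford and Winkel~\cite{CFW} attaches a new leaf to an edge or branch point $x$, chosen with probability $w_x/(n-\alpha)$, where
\begin{equation}\label{eq:w}
w_x=\begin{cases}1-\alpha&\text{for a leaf edge},\\ \gamma&\text{for any other edge},\\ (c-1)\alpha-\gamma&\text{for a branch point with $c$ children}.\end{cases}
\end{equation}
Iterating the rule from the one-leaf tree gives the growth process $(T_n)_{n\ge1}$. One step of the unlabelled \emph{$(\alpha,\gamma)$-chain} of S{\o}rensen~\cite{S} removes a uniform leaf and then applies the growth rule. The law of $T_n$ is stationary, and $n^{-\gamma}T_n$ converges to a continuum random tree $\cT$ \cite{CFW}. The choice $\alpha=\gamma=\frac12$ gives the rooted Aldous chain~\cite{A00} and the Brownian tree. The choice $\gamma=1-\alpha$ gives the stable tree of index $1/\alpha$.

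Aldous conjectured that his chain, run at $n^2$ steps per unit time, converges to a diffusion on continuum trees. The same conjecture is made in~\cite{S} for all $(\alpha,\gamma)$. Forman, Pal, Rizzolo and Winkel~\cite{FPRW} constructed the \emph{Aldous diffusion} as a continuous Markov process of weighted $\mathbb R$-trees, and proved convergence of finite-dimensional distributions. L\"ohr, Mytnik and Winter~\cite{LMW}, and Nussbaumer and Winter~\cite{NW} for $\alpha=\gamma$, obtained limits in a space of trees without distances. F\'eray and Rivera-Lopez~\cite{FR} give a general theory of such limits, and F\'eray and Teyssier~\cite{FT} show that the Aldous chain mixes in order $n^2$ steps.

This paper answers two questions that go beyond the existence of a tree-valued limit. The first concerns the excursions by which continuum trees are usually coded. Is the diffusion the image of a Markov evolution of the excursion? This direction is proposed in \cite[Section~1.2]{FPRW}. The second concerns the metric. Masses of subtrees follow Wright--Fisher diffusions~\cite{Pal}, but it was predicted in~\cite{LMW} that distances have no finite quadratic variation. How do they move?

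To order the trees, call a pair formed by a branch point and one of the subtrees directly above it a \emph{slot}.

\begin{defi}[Planar $(\alpha,\gamma)$-chain]\label{def:chain}
Each slot carries a mark in $[0,1]$, and the slots of a branch point are placed from left to right by increasing mark. A transition has two parts.
\begin{enumerate}
\item \emph{Down-step.} Remove a uniform leaf and the slot consisting of that leaf. If the parent has one slot left, suppress the parent and that slot.
\item \emph{Up-step.} Insert a leaf according to~\eqref{eq:w}. Insertion into a branch point creates one slot. Insertion into an edge creates a branch point with two slots. New slots receive independent uniform marks.
\end{enumerate}
All other slots persist and keep their marks.
\end{defi}

We always start from $T_n$ with independent uniform marks, so that the chain is stationary. When $\alpha=\gamma$, the trees are binary and the new leaf is simply put on the left or the right by a fair coin. After $m$ steps, let $H^n_m\in C[0,1]$ be the piecewise linear function that vanishes at $0$ and $1$, and whose value at $i/(n+1)$ is $n^{-\gamma}$ times the depth of the $i$th leaf from the left.

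\begin{thm}\label{thm:limit}
As $n\to\infty$, the process $(H^n_{\lfloor n^2t\rfloor})_{t\ge0}$ converges in distribution in $D([0,\infty),C[0,1])$ to a stationary Markov process $(H_t)_{t\ge0}$. Each $H_t$ is distributed as the height function of the uniformly ordered tree $\cT$. The paths are locally H\"older continuous in the uniform norm, of every order less than $\gamma/2$. If $\gamma=1-\alpha$, the process is reversible.
\end{thm}

For $\alpha=\gamma=\frac12$, the function $H_t$ is $2\sqrt2$ times a standard Brownian excursion. The trees that it codes form the Aldous diffusion, up to constant factors in time and distance; see Remark~\ref{rem:trees}.

For a closed interval $I$, put $B_t(I)=\min_IH_t$. This is the height of the last common ancestor of the leaves in $I$. Let $\ell(I,J)$ be the minimum of $H_0$ on the convex hull of $I\cup J$, which is the length shared by the two ancestral lines. Call $x\in(0,1)$ \emph{regular} if it almost surely codes a leaf of $\cT$. Almost every $x$ is regular, and in the Brownian case every $x$ is.

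\begin{thm}\label{thm:tangent}
Let $I_1,\dots,I_r$ be nondegenerate closed intervals with regular endpoints, and let $s_1,\dots,s_r\ge0$. As $\eps\downarrow0$, jointly with $H_0$,
\[
\Big(\eps^{-\gamma/2}\big(B_{\eps s_i}(I_i)-B_0(I_i)\big)\Big)_{i\le r}\xrightarrow{D}\big(W_{s_i}(I_i)\big)_{i\le r},
\]
where, given $H_0$, the field $W$ is centred Gaussian with
\[
\E\big[W_s(I)W_{s'}(J)\mid H_0\big]=\ell(I,J)\big(s^\gamma+s'^\gamma-|s-s'|^\gamma\big).
\]
\end{thm}

For fixed $s$, the field $W_s$ is a Brownian motion indexed by the tree. For fixed $I$ it is a fractional Brownian motion.

\begin{cor}\label{cor:rough}
Let $I$ be as above. Almost surely, on every nondegenerate compact time interval, $t\mapsto B_t(I)$ has finite $p$-variation for $p>2/\gamma$ and infinite $p$-variation for $p<2/\gamma$. It is not a semimartingale, and $H$ is not H\"older continuous of any order greater than $\gamma/2$ on any interval.
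\end{cor}

In the Brownian case the process is exactly solvable.

\begin{thm}\label{thm:spec}
Let $\alpha=\gamma=\frac12$. The semigroup $(P_t)$ of $H$, acting on $L^2$ of the excursion law, has an orthonormal basis of eigenfunctions. Its eigenvalues are $1$ and
\[
e^{-k(k-3/2)t},\qquad k\in\{4,\ 5,\ \tfrac{11}2,\ 6,\ \tfrac{13}2,\ 7,\dots\}.
\]
All have finite multiplicity, and for $t>0$ the eigenvalue $1$ is simple.
\end{thm}

Limits of down-up chains are usually derived from a commutation relation between the two steps, which makes the generator triangular on the densities of finite samples. This method is due to Borodin and Olshanski~\cite{BO}, Fulman~\cite{F} and Petrov~\cite{Pe}; see also~\cite{FR}. It does not apply directly to ordered trees, where a leaf that is replaced in the same place may return on the other side. The half-integers in Theorem~\ref{thm:spec} show that the limit is not of this polynomial type. Our main technique is to expand in the marks. Each term of the expansion follows finitely many slots until one of them disappears, and the commutation relation holds inside the components that these slots cut out.

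For the metric we write the depth of a branch point as the final value of an explicit martingale. In~\cite{FPRW}, distances are local times of a stable process viewed as functions of the level. Fractional Brownian limits for local times of symmetric stable processes go back to Rosen~\cite{R}. These are the closest precedents for Theorem~\ref{thm:tangent}, although we use neither. Our process differs from the reflected stochastic heat equation, which also preserves the excursion law~\cite{Z}. We treat only the stationary chain and the simple Markov property. The strong Markov property is known to fail for the Aldous diffusion~\cite{FPRW}.

The paper is organized as follows. Section~\ref{sec:pre} collects facts on urns and trees, and Section~\ref{sec:growth} proves estimates for the stationary tree. Section~\ref{sec:frames} shows that the transition kernels converge. Theorems~\ref{thm:limit}, \ref{thm:tangent} and~\ref{thm:spec} are proved in Sections~\ref{sec:tight}, \ref{sec:tangent} and~\ref{sec:spec}.

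\section{Preliminaries}\label{sec:pre}

Constants $c,C$ may depend on $\alpha,\gamma$ and on fixed exponents and time horizons, but never on $n$. We write $\lambda_k=k(k-1-\alpha)$. The \emph{size} of a part of a tree is its number of leaves, and its \emph{mass} is its size divided by $n$.

\subsection{Urn schemes}

\begin{lemma}\label{lem:urn}
\begin{enumerate}
\item Let $0<a\le1$ and $b\ge0$. Suppose that $V_k=v\ge1$ and $V_{j+1}-V_j\in\{0,1\}$, the value $1$ having conditional probability at most $(aV_j+b)/(j-\alpha)$. Then $\|V_n\|_p\le Cv(n/k)^a$ for all $n\ge k$ and $p\ge1$.
\item Choose $r$ leaves of $T_k$. The subtrees of $T_n$ grown from their leaf edges have total size at least $crn/k$, except with probability at most $Ce^{-cr}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For integer $p$, step $j$ multiplies the mean of the $p$th rising factorial of $V_j+b/a$ by at most $1+ap/(j-\alpha)$.

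(ii) This is trivial for $n\le2k$. By the P\'olya urn representation~\cite{Pi}, the size is $r$ plus a binomial variable with parameters $n-k$ and $\beta$. Here $\beta$ has the beta law with parameters $r(1-\alpha)$ and $k-\alpha-r(1-\alpha)$. Write $\beta$ as a ratio of gamma variables, and apply Chernoff bounds to these and to the binomial variable.
\end{proof}

\subsection{Frames}

A \emph{frame} in a tree is a finite set of branch points, closed under taking last common ancestors, with at least one \emph{chosen} slot at each. Every slot of a frame vertex that contains another frame vertex must be chosen. A frame partitions the leaves into \emph{components}, each with a parameter $\theta$.
\begin{itemize}
\item A \emph{terminal} component is a chosen slot containing no frame vertex. Here $\theta=-\alpha$.
\item An \emph{edge} component consists of the leaves hanging from the interior of the path between a frame vertex and the next frame vertex, or the root, below it. Here $\theta=\gamma$.
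\item A \emph{vertex} component consists of the unchosen slots of a frame vertex with $c$ chosen slots. Here $\theta=(c-1)\alpha-\gamma$.
\end{itemize}
The empty frame has the whole tree as a terminal component. Components with $\theta=0$ are always empty, and we omit them. Summing~\eqref{eq:w} shows that
\begin{equation}\label{eq:weight}
\text{a component of size $y$ has total insertion weight $y+\theta$.}
\end{equation}
Call a component \emph{mortal} if $\theta<0$. Under the chain, all chosen slots persist exactly until a mortal component is emptied. Until then we call the frame \emph{alive}. A finite set $A$ of slots generates a smallest frame in which they are chosen. This frame is alive exactly as long as all slots of $A$ persist.

A \emph{$k$-sample} of a component is the unordered shape that remains after deleting all but $k$ uniformly chosen leaves of it, keeping its points of attachment to the frame.

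\begin{lemma}\label{lem:comm}
Insert a leaf into a component of size $y$ by the growth rule, and take a $k$-sample. Assume $k\ge2$ if the component is mortal. The result has the following law. With probability
\[
\frac{k(k-1+\theta)}{(y+1)(y+\theta)},
\]
apply the growth rule to a $(k-1)$-sample of the old component. Otherwise, take a $k$-sample of the old component.
\end{lemma}

\begin{proof}
The new leaf is sampled with probability $k/(y+1)$. In that case, condition on the other $k-1$ sampled leaves. By~\eqref{eq:weight}, the new leaf attaches to a part $x$ of their shape with weight $w_x$ plus the number of unsampled leaves attached to $x$. The terms $w_x$ sum to $k-1+\theta$ and produce a growth step. The remaining terms produce the same shape as sampling one more old leaf.
\end{proof}

\subsection{The continuum tree}\label{sec:crt}

We use the following known facts. The tree $\cT$ is a self-similar fragmentation tree with infinite dislocation measure. It is binary if $\alpha=\gamma$, and all its branch points have infinite degree if $\alpha>\gamma$ \cite{CFW}. The shape $S_n$ spanned by $n$ independent leaves of $\cT$ has the law of the unlabelled tree $T_n$. Distances in $S_n$ between the root and fixed sampled leaves, multiplied by $n^{-\gamma}$, converge almost surely to those in $\cT$ \cite{CFW,HMPW}. If the slots of $\cT$ are ordered by independent uniform marks, then $\cT$ is coded by a continuous height function $H$ \cite{HM}. The sampled leaves correspond to independent uniform points $U_1,U_2,\ldots$ of $[0,1]$.

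The trees $S_n$ inherit the marks, so each has the stationary law of Definition~\ref{def:chain}. When $\alpha>\gamma$, the marks are determined by $H$, by the law of large numbers at each branch point. When $\alpha=\gamma$, only the order of the two marks at a branch point ever matters. We may therefore regard $S_n$ as a function of $H$ and a symmetric function of $U_1,\dots,U_n$.

\section{A planar growth process}\label{sec:growth}

In this section $T_1\subset T_2\subset\cdots$ is the growth process, and each slot receives its mark when it is created. We write $V\prec a$ if $\|V\|_p\le Ck^\eps a$ for all $p$ and $\eps>0$, uniformly in $n\ge k$. An event is \emph{overwhelming} if it fails with probability $O(k^{-p})$ for every $p$. A branch point is \emph{$\kappa$-stout} if two of its slots have mass at least $\kappa$.

\begin{lemma}\label{lem:static}
The height of $T_n$ has $L^p$ norm at most $Cn^\gamma$. For each $\eps>0$ and $k\le n$, the following events are overwhelming.
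\begin{enumerate}
\item Any two leaves whose ranks differ by at most $n/k$ are within distance $k^\eps(n/k)^\gamma$. The first and last leaves are within this distance of the root.
\item Every $k^{\eps-1}$-stout branch point is a branch point of $T_k$.
\item Every run of $\lceil k^\eps n/k\rceil$ consecutive leaves contains the first leaf of a slot $\sigma$ such that $\sigma$ and some sibling slot on its left both have mass at least $c/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $T_k$ as a frame in $T_n$. By Lemma~\ref{lem:urn}(i) and union bounds, its terminal and edge components all have size $\prec n/k$. Its edges are stretched into paths of length $\prec(n/k)^\gamma$. A vertex component with $d$ chosen slots has size $\prec dn/k$. The subtree grown from leaf $j$ has size at most $Cn/j$ in $L^p$. Summing $p$th powers over $j>k$ shows that all slots containing no leaf of $T_k$ have size $\prec n/k$. This gives (ii).

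Apply these bounds along the sizes $k,2k,4k,\dots,n$. Each vertex of one tree in this sequence is $\prec1$ edges away from the previous tree. At size $2^ik$ these edges are stretched to length $\prec(n/2^ik)^\gamma$, with losses $(2^ik)^\eps$. Summing over $i$, every vertex of $T_n$ is at distance $\prec(n/k)^\gamma$ from the subtree spanned by $T_k$. The case $k=1$ bounds the height.

The path from a leaf of $T_k$ down to its common ancestor with the next leaf uses only rightmost slots before it reaches that ancestor. Given the unordered tree, the slots on an ancestral line are rightmost independently, each with probability at most $\frac12$. The same holds for leftmost slots. Hence consecutive leaves of $T_k$ are $\prec1$ edges apart in $T_k$, and the extreme leaves are $\prec1$ edges from the root. By Lemma~\ref{lem:urn}(ii), a run of $n/k$ leaves of $T_n$ contains $\prec1$ leaves of $T_k$. This proves (i).

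The leaves between two consecutive leaves of $T_k$, or beyond an extreme one, lie in $\prec1$ terminal or edge components and in $\prec1$ corners of branch points. At a branch point with $d$ slots in $T_k$, a corner corresponds to an interval of marks of length $u\prec1/d$. The later slots fall into it independently with probability $u$. Their sizes are $\prec n/k$ and sum to $\prec dn/k$. By Bernstein's inequality the corner holds $\prec n/k$ leaves.

A run as in (iii) therefore contains $r\ge k^{\eps/2}$ consecutive leaves of $T_k$. Their terminal components have total size at least $crn/k$, and each has size at most $k^{\eps/4}n/k$. So two of them have size at least $cn/(2k)$. Their last common ancestor provides the required slots.
\end{proof}

Part (i) shows that the height functions of $S_n$ are tight in $C[0,1]$. Their values at the sampled leaves converge, so they converge to $H$ uniformly in probability.

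We next approximate the depth $D$ of a branch point $v$. At each of the $D-1$ branch points strictly below $v$, the slots that do not lead to $v$ form a \emph{bush}. A bush of size $b$, together with its branch point, has insertion weight $b-\gamma$. Put
\[
\phi_j(b)=1-\binom{n-b}{j}\Big/\binom nj,\qquad Y_j=1+\sum_{\text{bushes}}\phi_j(b),\qquad Z_j=\frac{Y_j}{c_j},
\]
where $c_j=\Gamma(j-\alpha+\gamma)/\Gamma(j-\alpha)\sim j^\gamma$. Thus $Y_j-1$ is the mean number of bushes hit by a sample of $j$ leaves, and $Z_n=D/c_n$. The number of bushes hit is at most the height of the sample, and the sample has the law of $T_j$. Hence
\begin{equation}\label{eq:Zbound}
\big\|\max_vZ_j(v)\big\|_p\le C\qquad(1\le j\le n).
\end{equation}

\begin{lemma}\label{lem:Z}
Let $v$ be a branch point of $T_k$, selected as a function of $T_k$. For $j\le j'\le n$, the variables $Z$ computed in $T_n$ satisfy
\begin{align*}
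\|Z_j-Z_{j'}\|_p&\le Cj^{-\gamma/2}+C(k/j)^\gamma,\\
\|Z_j-Z_{j'}\|_2&\le C(j^{-\gamma}-j'^{-\gamma})^{1/2}+C(k/j)^\gamma.
\end{align*}
\end{lemma}

\begin{proof}
By~\eqref{eq:Zbound} we may assume $j\ge k$. The depth $D_i$ of $v$ in $T_i$ increases with probability $\gamma D_i/(i-\alpha)$. So $D_i/c_i$ is a martingale. It is bounded in $L^p$, its increments are at most $Ci^{-\gamma}$, and its conditional variances are at most $Ci^{-1-\gamma}D_i/c_i$. The Burkholder--Rosenthal inequality~\cite{HH} and orthogonality give both bounds for $D_j/c_j-D_{j'}/c_{j'}$, without the last term.

List the $n$ leaves in uniformly random order. Let $N_j-1$ be the number of bushes hit by the first $j$ of them, so that $Y_j=\E[N_j\mid T_k,T_n]$. Given $T_k$, the leaves $k+1,\dots,n$ are allocated to the bushes and to the subtree above $v$ by a Chinese restaurant scheme, which is exchangeable~\cite{Pi}. Reading these leaves in the random order thus gives a copy $(D'_i)$ of $(D_i)$.

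Between $j-k$ and $j$ of the first $j$ listed leaves have labels above $k$. Therefore
\[
|N_j-D'_j|\le D_k+D'_{(j+k)\wedge n}-D'_j.
\]
The right side has $L^p$ norm at most $C(k^\gamma+kj^{\gamma-1}+1)\le Ck^\gamma$. The same holds with $j'$ in place of $j$. Jensen's inequality finishes the proof.
\end{proof}

\section{A Markov chain on frames}\label{sec:frames}

We first show that few slots survive for a time of order $n^2$. Put $\eta=\gamma/(1+\gamma)$.

\begin{lemma}\label{lem:surv}
Let $y_m$ be the size after $m$ steps of a given slot, or of all slots of a given branch point except a specified one. Set $y_m=0$ once the slot, respectively the branch point, has disappeared. From any initial tree, $\E y_m\le Cy_0$ for $m\le tn^2$. If $m/n^2\to t>0$, then $\P(y_m>0)\le C(y_0/n)^{1+\eta}$.
\end{lemma}

\begin{proof}
A down-step removes one of the $y$ leaves with probability $y/n$. An up-step from $y\ge1$ adds one with probability at most $(y-\gamma)/(n-1-\alpha)$. So, while $y>0$, its drift per step is at most $-\gamma/n+Cy/n^2$. This gives $\E y_m\le Cy_0$. Summing the drifts then gives
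\begin{equation}\label{eq:first}
\P(y_m>0)\le Cy_0n/m.
\end{equation}

Define $f$ by $f(0)=0$, $f(1)=1$ and
\[
(y-\gamma)\big(f(y+1)-f(y)\big)=y\big(f(y)-f(y-1)\big)=:a(y).
\]
Both $f$ and $a$ are increasing and of order $y^{1+\gamma}$. The drift of $f(y)$ is at most $-a(y)/n+a(y)/(n-1-\alpha)\le Cf(y)/n^2$. Hence $\E y_m^{1+\gamma}\le Cy_0^{1+\gamma}$. H\"older's inequality and~\eqref{eq:first} give $\E y_{\lfloor m/2\rfloor}\le Cy_0(y_0/n)^\eta$. Apply~\eqref{eq:first} once more from time $\lfloor m/2\rfloor$.
\end{proof}

\begin{lemma}\label{lem:tail}
Start the chain from $S_n$, and let $m/n^2\to t>0$. Let $\pi_{k,n}$ be the conditional probability, given $S_n$, that some slot of $S_n$ which is not a slot of $S_k$ persists for $m$ steps. Then $\lim_k\limsup_n\pi_{k,n}=0$ almost surely.
\end{lemma}

\begin{proof}
Let $\delta$ be the largest mass of a component of the frame $S_k$. These partitions refine as $k$ grows and eventually separate almost every pair of leaves of $\cT$. So $\lim_k\lim_n\delta=0$. The unchosen slots of frame vertices are disjoint and have mass at most $\delta$. By Lemma~\ref{lem:surv} they contribute at most $C\delta^\eta$.

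For a branch point $v$, let $b_v$ be the mass of its slots other than a heaviest one. If $v$ is outside the frame, then $b_v\le\delta$. Fix a leaf, and list from top to bottom the branch points $v_1,v_2,\ldots$ at which it is counted in $b_v$. The slot of $v_{i+1}$ containing the leaf has mass at least $b_{v_i}$, and so does the heaviest slot of $v_{i+1}$. Hence $b_{v_{i+2}}\ge2b_{v_i}$. Averaging over the leaf gives
\[
\sum_{v:\,b_v\le\delta}b_v^{1+\eta}\le C\delta^\eta.
\]
By Lemma~\ref{lem:surv}, $\pi_{k,n}\le C\delta^\eta$.
\end{proof}

Now fix a frame. By~\eqref{eq:weight}, the masses of its components form a Markov chain while the frame is alive. Up to $O(n^{-3})$, the increments have means $(\theta_i+\alpha x_i)/n^2$ and covariances $2x_i(\delta_{ij}-x_j)/n^2$. As in~\cite{Pal,S}, the rescaled chain converges to the Wright--Fisher diffusion $X$ with generator
\begin{equation}\label{eq:WF}
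\mathcal G=\sum_{i,j}x_i(\delta_{ij}-x_j)\partial_i\partial_j+\sum_i(\theta_i+\alpha x_i)\partial_i,
\end{equation}
as long as the mortal masses stay above a fixed positive level. Indeed, on that region $\mathcal G$ agrees with an operator whose drift is Lipschitz and points into the simplex. The martingale problem for such an operator is well posed \cite[Theorem~8.2.8]{EK}. Let $\zeta$ be the first time that a mortal coordinate of $X$ vanishes.

For a function $\varphi$ of $d$-samples, let $q_\varphi$ be its mean, regarded as a function of the component. Let $\mathsf U\varphi$ be the function of $(d-1)$-samples obtained by averaging $\varphi$ over one growth step. Consider the pure death process started from $d$ with rates $j(j-1+\theta)$. It is absorbed at $1$ for a mortal component and at $0$ otherwise. With $N_a$ its state at time $a\in[0,\infty]$, put
\[
\mathsf D_aq_\varphi=\sum_j\P(N_a=j)\,q_{\mathsf U^{d-j}\varphi}.
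\]

\begin{prop}\label{prop:frame}
Fix a frame of $\cT$, start the chain from $S_n$, and let $m/n^2\to t$. Let $g=\psi(x)\prod_iq_{\varphi_i}$, where $\varphi_i$ is a function of $d_i$-samples of component $i$. Suppose that $\psi$ is continuous and vanishes on $\{x_i=0\}$ whenever $i$ is mortal or $d_i\ge1$. Then, almost surely, the conditional expectation of $g\,1_{\{\mathrm{alive}\}}$ at step $m$ converges to
\begin{equation}\label{eq:Q}
Q_tg=\E_x\Big[\psi(X_t)\prod_i\mathsf D_{a_i}q_{\varphi_i};\ t<\zeta\Big],\qquad a_i=\int_0^t\frac{ds}{X_i(s)}.
\end{equation}
Here $x$ and the functions $q$ are evaluated at the components of the frame in $\cT$.
\end{prop}

\begin{proof}
The initial masses converge to positive limits, and the initial sample laws converge, by the law of large numbers. By Lemma~\ref{lem:surv}, a mortal mass that falls below $\delta$ exceeds $\delta'$ at step $m$ with probability at most $C\delta/\delta'$. Since $\psi$ vanishes when a mortal mass does, we may stop the chain when a mortal mass falls below $\delta$, and let $\delta\downarrow0$ at the end.

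Condition on the component in which each deletion and insertion takes place. The components then evolve independently. Trace a sample of one of them backwards in time. A deletion leaves its law unchanged, and an insertion acts as in Lemma~\ref{lem:comm}. The final sample is therefore grown from an initial sample, whose size is given by a death chain. The clock of this chain is the sum of $1/((y+1)(y+\theta_i))$ over the insertions into the component.

An insertion occurs with probability $(y+\theta_i)/(n-1-\alpha)$. So, while the mass is bounded below, the clock converges to $\int ds/X_i(s)$ jointly with the masses, and its jumps tend to zero. The death chain then converges to $N$.

If $X_i$ reaches $0$, the integral diverges by that time. Otherwise $\log X_i$ would have finite drift and finite quadratic variation, and could not tend to $-\infty$. In this case the discrete clock tends to infinity and the death chain is absorbed, again in agreement with~\eqref{eq:Q}.
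\end{proof}

Let $P^n_m$ be the $m$-step kernel of the planar chain.

\begin{prop}\label{prop:kernel}
For each $t>0$ there is a contraction $P_t$ on $L^2(\sigma(H))$ with the following property. If $F_n(S_n)\to F(H)$ in $L^2$ and $m/n^2\to t$, then $P^n_mF_n(S_n)\to P_tF(H)$ in $L^2$.
\end{prop}

\begin{proof}
For an ordered tree $\mathbf s$ with $r$ leaves, let $p_{\mathbf s}$ be the probability that $r$ sampled leaves span $\mathbf s$. Then $p_{\mathbf s}(S_n)\to p_{\mathbf s}(H)$ almost surely. The limits span an algebra of bounded functions. They determine the conditional law of the ordered shape of each $S_n$, and hence they determine $H$, the limit of the height functions. Their span is therefore dense in $L^2(\sigma(H))$. The operators $P^n_m$ are $L^2$ contractions, so it suffices to treat $F_n=p_{\mathbf s}$.

Given an unordered sample, the indicator that its marks $(\omega_\sigma)$ order it as $\mathbf s$ has a Hoeffding expansion
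\[
\sum_Ah_A\big((\omega_\sigma)_{\sigma\in A}\big).
\]
The sum runs over the sets $A$ of slots of the sample. Each $h_A$ is bounded in terms of $r$ and has mean zero in each argument. It depends only on the shape of the sample and the position of $A$ in it.

Apply this to a sample taken at step $m$, and average over the marks created during the $m$ steps. The unordered evolution does not depend on the marks. So all terms in which $A$ contains a new slot vanish. Thus $P^n_mp_{\mathbf s}(S_n)$ is a sum over sets $A$ of slots of $S_n$. The sets that are not contained in $S_k$ contribute at most $C\pi_{k,n}$ in total.

Fix one of the remaining sets $A$, and consider the frame that it generates. Its term is an expectation on the event that this frame is alive. The samples of the components determine whether $A$ consists of slots of the whole sample, and they determine $h_A$. Every mortal component must contain a sampled leaf. Up to an error $O(1/n)$, the integrand is thus a finite sum of functions $g$ as in Proposition~\ref{prop:frame}, with monomials $\psi$. So the term converges.

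By Lemma~\ref{lem:tail}, $P^n_mp_{\mathbf s}(S_n)$ converges almost surely, to a limit that depends on $m$ only through $t$. The limit is invariant under finite permutations of $(U_i)$. By the Hewitt--Savage law it is a function of $H$.
\end{proof}

\section{Convergence of the height functions}\label{sec:tight}

Throughout this section $t=m/n^2\le1$. We follow a slot $\sigma$, its branch point $v$ and one sibling slot, all selected from the initial unordered tree. All processes are stopped at a stopping time of the unordered chain, before which both slots have size at least $2$. We first control horizontal motion.

\begin{lemma}\label{lem:horizontal}
Over $m$ steps, the mass of $\sigma$ and the mass to the left of $\sigma$ both change by at most $Ct^{1/2}$ in $L^p$.
\end{lemma}

\begin{proof}
Count the other slots of $v$ as one more bush. Consider any one of three families of disjoint parts: $\sigma$ alone, the bushes, or the slots of the bushes. A part has mass zero before its creation and after its disappearance. Let $\Delta_i$ be the change in the mass of part $i$ since time $0$, and let $V=\sum_i\Delta_i^2$.

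In one step at most two masses change, each by $1/n$. A living part of size $b$ has weight $b-\alpha$ or $b-\gamma$, so its mass has drift $O(n^{-2})$. A part not yet created has $\Delta_i=0$. Since $\sum_i|\Delta_i|\le2$, the drift of $V$ is $O(n^{-2})$. Its increments are $O(\sqrt V/n+n^{-2})$. Induction on the integer $p$ gives $\E V^p\le Ct^p$. In particular, the first claim holds.

Let $\sigma(w)$ be the slot of $w$ that leads to $\sigma$, with $\sigma(v)=\sigma$. It stays the same throughout the life of $w$. The mass to the left of $\sigma$ changes by
\[
\sum_w\ \sum_{\rho\text{ in the bush at }w}1\{\omega_\rho<\omega_{\sigma(w)}\}\,\Delta_\rho.
\]
Condition on the unordered evolution, so that all marks are independent. Given the marks $\omega_{\sigma(w)}$, Hoeffding's inequality bounds the fluctuations of this sum by $C(\sum_\rho\Delta_\rho^2)^{1/2}$ in $L^p$. Its conditional mean is $\sum_w\omega_{\sigma(w)}\Delta_w$, where $\Delta_w$ refers to the bush at $w$. This in turn fluctuates by at most $C(\sum_w\Delta_w^2)^{1/2}$ around $\frac12\sum_w\Delta_w=-\frac12\Delta_\sigma$. The bounds for the three families finish the proof.
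\end{proof}

For vertical motion, let $(K_i)$ be an auxiliary death chain started from $n$. It moves from $j\ge2$ to $j-1$ with probability $\lambda_j/\lambda_n$. Its drift is at most $-c(K-1)^2/n^2$, and the drift of $1/K$ is at most $1/\lambda_n$. Hence, for $1\le i\le n^2$,
\begin{equation}\label{eq:K}
\E K_i\le Cn^2/i,\qquad \E[1/K_i]\le1/n+Ci/n^2.
\end{equation}
For $1\ll j\ll n$, the time to reach $j$ is a sum of independent geometric variables. It has mean $(1+o(1))n^2/j$ and variance $O(n^4/j^3)$. Therefore
\begin{equation}\label{eq:KLLN}
iK_i/n^2\to1\quad\text{in probability, if }n\ll i\ll n^2.
\end{equation}
Write $Z_j(i)$ for the variable $Z_j$ of $v$ at step $i$, and define
\begin{equation}\label{eq:M}
M_i=\sum_j\P(K_{m-i}=j)\,Z_j(i),\qquad0\le i\le m.
\end{equation}
The final value $M_m=Z_n(m)$ is the rescaled depth of $v$.

\begin{lemma}\label{lem:mart}
Up to a drift $O(n^{-2})$ per step, $M$ is a martingale. Its martingale increments are bounded by $Cn^{-\gamma}$. The increment from $i$ to $i+1$ has conditional variance at most
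\begin{equation}\label{eq:var}
Cn^{-2}\sum_j\P(K_{m-i-1}=j)\,j^{1-\gamma}\big(Z_j(i)+Z_n(i)\big).
\end{equation}
Consequently, the total change of the stopped process is at most $Ct^{\gamma/2}$ in $L^p$ when $t\ge1/n$.
\end{lemma}

\begin{proof}
A down-step preserves the mean of $Y_j$ for $j\le n-1$, where $Y_j$ is computed afterwards with $n-1$ leaves. After the up-step, a sample of size $j$ contains the new leaf with probability $j/n$. Condition on the other $j-1$ sampled leaves. The new leaf hits an additional bush if it is inserted into a missed bush or into an edge below $v$. The weight of these insertions is the total size of the missed bushes, plus $\gamma$ times one more than the number of bushes hit. Its mean is $(n-j)(Y_j-Y_{j-1})+\gamma Y_{j-1}$. So the mean of $Y_j$ after the step is
\begin{multline*}
\frac{n-j}nY_j+\frac jn\Big(Y_{j-1}+\frac{(n-j)(Y_j-Y_{j-1})+\gamma Y_{j-1}}{n-1-\alpha}\Big)\\
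=\Big(1-\frac{\lambda_j}{\lambda_n}\Big)Y_j+\frac{\lambda_j}{\lambda_n}\frac{c_j}{c_{j-1}}Y_{j-1}.
\end{multline*}
Thus $Z_j$ has drift $(\lambda_j/\lambda_n)(Z_{j-1}-Z_j)$ for $j\ge2$. This is cancelled by the change of the coefficients in~\eqref{eq:M}. The variable $Z_1$ is an affine function of the mass above $v$, so its drift is $O(n^{-2})$.

Put $\delta_j(b)=\phi_j(b)-\phi_j(b-1)$. This is the probability that the sample meets a bush of size $b$ exactly in one specified leaf. It decreases in $b$, and
\begin{equation}\label{eq:delta}
\delta_j(b)\le\frac jn\,e^{-(j-1)(b-1)/n},\qquad b\,\delta_j(b)\le\phi_j(b).
\end{equation}
So one step changes $Z_j$ by at most $Cj^{1-\gamma}/n$. The mean square of the change is at most
\[
\frac C{c_j^2}\Big(\sum_{\text{bushes}}\frac bn\,\delta_j(b)^2+\frac Dn\,\frac{j^2}{n^2}\Big)\le Cn^{-2}j^{1-\gamma}\big(Z_j+(j/n)^{1-\gamma}Z_n\big),
\]
where the second term accounts for the creation of a bush. Jensen's inequality gives~\eqref{eq:var}.

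By stationarity, \eqref{eq:Zbound} and~\eqref{eq:K}, the sum of the conditional variances has $L^p$ norm at most $Ct^\gamma$. The last claim follows from the Burkholder--Rosenthal inequality.
\end{proof}

\begin{prop}\label{prop:holder}
For all $p\ge1$ and $\beta<\gamma/2$, and for $1/n\le t\le1$,
\[
\big\|\sup_x|H^n_m(x)-H^n_0(x)|\big\|_p\le Ct^\beta.
\]
\end{prop}

\begin{proof}
By the height bound in Lemma~\ref{lem:static}, we may assume that $t$ is small and discard events of probability $O(t^q)$ for all $q$. Fix a small $\eps>0$. Put $k=\lfloor t^{\eps-1/2}\rfloor$, and let $\kappa=c/k$ be as in Lemma~\ref{lem:static}(iii). Realize the initial tree by the growth process.

There are at most $\kappa^{-3}$ ordered pairs of sibling slots of mass at least $\kappa$. Follow each pair until one of its masses falls below $\kappa/2$. By Lemma~\ref{lem:horizontal} and a union bound, we may assume that this happens for no pair by step $m$. We may also assume that the left endpoint of each of these slots moves by at most $1/k$.

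By Lemma~\ref{lem:static}(ii), we may assume that all their branch points belong to $T_{k'}$, where $k'=\lfloor t^{-1/2}\rfloor$. For each branch point of $T_{k'}$, Lemma~\ref{lem:Z} and~\eqref{eq:K} give
\[
\|M_0-Z_n(0)\|_q\le C\,\E\big[K_m^{-\gamma/2}+(k'/K_m)^\gamma\big]\le Ct^{\gamma/2}.
\]
By Lemma~\ref{lem:mart} and another union bound, the rescaled depths of all the branch points that we follow change by at most $t^{\gamma/2-\eps}$.

Let $x\in[0,1]$. By Lemma~\ref{lem:static}(iii), within distance $Ck^{\eps-1}$ of $x$ lies the left endpoint of the right-hand slot of one of the pairs. At step $m$ this endpoint is still within $Ck^{\eps-1}$ of $x$. At both times, the two leaves next to the endpoint have the branch point $v$ of the pair as their last common ancestor. Apply Lemma~\ref{lem:static}(i) at both times. It shows that $H^n_0(x)$ and $H^n_m(x)$ differ from the respective rescaled depths of $v$ by at most $Ck^{2\eps-\gamma}$. Since $\eps$ is arbitrary, the result follows.
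\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
For $1\le m<n$, compare both $H^n_0$ and $H^n_m$ with $H^n_{m+n}$. Proposition~\ref{prop:holder} gives the bound $Cn^{-\beta}\le Ct^{\beta/2}$. So a moment bound of order $t^{\beta/2}$ holds for all $m\le n^2$. The one-time marginals are tight in $C[0,1]$. Kolmogorov's criterion therefore gives tightness, with continuous limit points. These satisfy the bound of Proposition~\ref{prop:holder} for all $t\le1$, which gives the H\"older continuity.

Let $f_0,\dots,f_r$ be bounded and continuous on $C[0,1]$, and let $0=t_0<\dots<t_r$. Repeated use of Proposition~\ref{prop:kernel} gives
\[
\E\prod_{i=0}^rf_i\big(H^n_{\lfloor n^2t_i\rfloor}\big)\longrightarrow\E\Big[f_0\,P_{t_1}\big(f_1\,P_{t_2-t_1}(\cdots P_{t_r-t_{r-1}}f_r)\big)(H)\Big].
\]
So the limit is unique and Markov, with transition operators $P_t$.

If $\gamma=1-\alpha$, the leaf labels of $T_n$ are exchangeable~\cite{CFW}. A step then resamples the position of a uniform leaf from its conditional law, so the labelled unordered chain is reversible. Attaching an independent mark to each slot for its lifetime preserves reversibility, which passes to the limit.
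\end{proof}

\begin{rem}\label{rem:trees}
The weighted tree coded by an excursion depends continuously on the excursion. By Lemma~\ref{lem:static}(i) with $k=n$, the tree coded by $H^n_m$ is uniformly close to the rescaled discrete tree over $O(n^2)$ steps. The terms $A=\emptyset$ in the proof of Proposition~\ref{prop:kernel} show that $P_t$ preserves functions of $\cT$. So the trees coded by $H_t$ form the continuous Markov limit conjectured in~\cite{S}. For $\alpha=\gamma=\frac12$, the limit theorem of~\cite{FPRW} identifies it with the Aldous diffusion.
\end{rem}

\section{The motion of branch points}\label{sec:tangent}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
Take a sequence $\eps\to0$. By Theorem~\ref{thm:limit}, we may choose $n=n(\eps)\ge\eps^{-2}$ so large that it suffices to prove the statement for $H^n$. Measure time in units of $\eps n^2$ steps. Fix $R\ge1$, and start the stationary chain at time $-R$.

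\smallskip
\emph{Step 1: reduction to fixed branch points.} Let $v_I$ be the last common ancestor, at time $-R$, of the leaves with positions in $I$. In $\cT$, the two regular endpoints of $I$ lie in the interiors of two sibling slots. So, with probability close to $1$ for small $\delta$, two slots of $v_I$ contain the $\delta$-neighbourhoods of these endpoints. The choice of $\delta$ does not depend on $R$.

There are boundedly many pairs of sibling slots of mass at least $\delta$. By Lemma~\ref{lem:horizontal}, with probability tending to $1$, they all keep mass at least $\delta/2$ until time $\max_is_i$. We stop if they do not. Their endpoints have moved by $o(1)$ at the times $0,s_1,\dots,s_r$, so $v_I$ is still the last common ancestor at those times. By Lemma~\ref{lem:static}(i) with $k=n$, its rescaled depth differs from $\min_IH^n$ by $o(\eps^{\gamma/2})$ in probability.

\smallskip
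\emph{Step 2: the initial values.} Let $M^{s,I}$ be the process~\eqref{eq:M} for $v_I$, run from time $-R$ to time $s$. By Lemma~\ref{lem:static}(ii), with probability close to $1$ all the $v_I$ are branch points of $T_k$, for a fixed $k$ that does not depend on $R$. For each branch point of $T_k$, use the second bound of Lemma~\ref{lem:Z} with \eqref{eq:K} and~\eqref{eq:KLLN}. The initial values of the processes ending at times $s$ and $0$ differ in $L^2$ by at most
\begin{equation}\label{eq:init}
C\eps^{\gamma/2}\Big(\big((R+s)^\gamma-R^\gamma\big)^{1/2}+o(1)\Big).
\end{equation}
Since $\gamma<1$, this is negligible when first $\eps\to0$ and then $R\to\infty$.

\smallskip
\emph{Step 3: the covariation.} Fix $I,J$, write $\ell=\ell(I,J)$, and let $w$ be the last common ancestor of $v_I$ and $v_J$. It remains $\delta/2$-stout. At a time $u<s\wedge s'$, put
\[
\mu_\eps=\eps^\gamma\sum_{\text{bushes below }w}\boldsymbol\delta_{b/(\eps n)},
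\]
where $\boldsymbol\delta$ denotes a point mass. Let $\eps j\to z\in(0,\infty)$. By stationarity and Lemmas~\ref{lem:static}(ii) and~\ref{lem:Z}, we have $Z_j(w)-Z_n(w)\to0$ in probability. By Lemmas~\ref{lem:Z} and~\ref{lem:mart}, also $Z_n(w)=\ell+o(1)$. Moreover $\phi_j(b)\sim1-e^{-jb/n}$ uniformly in $b$. Hence $\int(1-e^{-zx})\,\mu_\eps(dx)=\ell z^\gamma+o(1)$ in probability, for each $z>0$. These functions of $z$ are concave, so their derivatives converge:
\begin{equation}\label{eq:mu}
\int xe^{-zx}\,\mu_\eps(dx)=\gamma\ell z^{\gamma-1}+o(1).
\end{equation}

Let also $\eps j'\to z'$. We claim that the one-step conditional covariance of $Z_j(v_I)$ and $Z_{j'}(v_J)$ is
\begin{equation}\label{eq:cov}
\frac2{c_jc_{j'}}\sum_{\text{bushes below }w}\frac bn\,\delta_j(b)\delta_{j'}(b)+o(n^{-2}\eps^{\gamma-1}).
\end{equation}
The down-step and the up-step each contribute half of the sum. The other terms are as follows.
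\begin{itemize}
\item New bushes, and the correction $-\gamma$ to the weight of each bush, contribute a relative error $O((\eps n)^{\gamma-1})$, as in the proof of Lemma~\ref{lem:mart}.
\item The mean absolute change in a half-step is $O(1/n)$ in probability, by~\eqref{eq:delta}. So products of means, and cross terms between the two half-steps, are $O(n^{-2})$.
\item Bushes on the two ancestral lines that are not below $w$ are disjoint, unless one of them is based at $w$ and contains $v_I$ or $v_J$. Such a bush has mass at least $\delta$, and its contribution is exponentially small by~\eqref{eq:delta}.
\end{itemize}
We have $\delta_j(b)\sim\delta_j(b+1)\sim(j/n)e^{-jb/n}$ for bounded $jb/n$, and~\eqref{eq:delta} controls the tails. This proves~\eqref{eq:cov}. By~\eqref{eq:mu}, it equals
\[
n^{-2}\eps^{\gamma-1}\big(2\gamma\ell\,(zz')^{1-\gamma}(z+z')^{\gamma-1}+o(1)\big).
\]

By~\eqref{eq:KLLN}, the relevant values for $M^{s,I}$ and $M^{s',J}$ are $z=1/(s-u)$ and $z'=1/(s'-u)$. The bounds \eqref{eq:var}, \eqref{eq:Zbound} and~\eqref{eq:K} give uniform integrability. They also show that the times within $h$ of $s\wedge s'$ contribute at most $Ch^{\gamma/2}\eps^\gamma$ in mean. So the predictable covariation, divided by $\eps^\gamma$, is
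\[
2\gamma\ell\int_{-R}^{s\wedge s'}(s+s'-2u)^{\gamma-1}\,du+o(1)=\ell\big((s+s'+2R)^\gamma-|s-s'|^\gamma\big)+o(1).
\]

\smallskip
\emph{Step 4: conclusion.} The jumps are $O(n^{-\gamma})$ and the total drifts are $O(\eps)$. Both are $o(\eps^{\gamma/2})$. The height functions at times $-R$ and $0$ are asymptotically equal. Apply the martingale central limit theorem~\cite{HH} conditionally on the initial tree. The total changes of the $M^{s,I}$, divided by $\eps^{\gamma/2}$, converge jointly with $H_0$ to conditionally Gaussian variables with the covariance just found.

Subtract the variables for $s=0$. The covariance of the differences is $\ell$ times
\[
s^\gamma+s'^\gamma-|s-s'|^\gamma+\big[(s+s'+2R)^\gamma-(s+2R)^\gamma-(s'+2R)^\gamma+(2R)^\gamma\big].
\]
The bracket tends to $0$ as $R\to\infty$. Together with~\eqref{eq:init}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rough}]
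Finiteness for $p>2/\gamma$ follows from Theorem~\ref{thm:limit}. Divide a rational time interval into equal parts of length $\eps$. We have $B_0(I)>0$ almost surely. By stationarity and Theorem~\ref{thm:tangent}, the expected proportion of increments smaller than $h\eps^{\gamma/2}$ in absolute value tends to $0$, as first $\eps\to0$ and then $h\to0$. For $p<2/\gamma$, the sum of the $p$th powers of the increments therefore tends to infinity in probability, and almost surely along a subsequence. The choice $p=2$ excludes the semimartingale property. Taking $p$ close to $2/\gamma$ excludes the higher H\"older exponents.
\end{proof}

\section{The spectrum in the Brownian case}\label{sec:spec}

Let $\alpha=\gamma=\frac12$. Given $\cT$, the excursion $H$ is specified by independent fair signs at the branch points. We use frames in which both slots of each vertex are chosen. Their components are terminal, with $\theta=-\frac12$, or edge components, with $\theta=\frac12$.

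A \emph{pattern} is a finite ordered binary tree with at least two leaves, together with a set $V$ of its branch points that includes all those adjacent to a leaf. An \emph{embedding} $\xi$ is an isomorphism of unordered trees from the pattern to a frame of $\cT$, under which leaves correspond to terminal components. Put $e_v(\xi)=1$ if $\xi$ preserves the order at $v$, and $e_v(\xi)=-1$ otherwise. Every nonempty finite set of branch points of $\cT$ is the image of $V$ for some pattern, which is unique up to isomorphism.

Let $\mathbf c(\xi)$ record the masses and all sample laws of the components. These data determine $\cT$ together with the frame. Let $\mathfrak m$ be the intensity measure of the points $\mathbf c(\xi)$.

\begin{lemma}\label{lem:chaos}
Up to a constant factor, $\mathfrak m$ is the product of $\prod_ix_i^{\theta_i-1}dx$ on the simplex and one probability law for each component. The map
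\[
\mathcal I(g)=\sum_\xi g(\mathbf c(\xi))\prod_{v\in V}e_v(\xi)
\]
is bounded from $L^2(\mathfrak m)$ to $L^2(\sigma(H))$. Its ranges, over all patterns, span a dense subspace of the orthogonal complement of $L^2(\sigma(\cT))$. Moreover, $P_t\mathcal I(g)=\mathcal I(Q_tg)$.
\end{lemma}

\begin{proof}
Let the pattern have $r$ leaves. The first $r$ sampled leaves select $\xi$ with probability equal to the product of its terminal masses. In the present case the labelled sequence $(S_n)$ is the growth process, because the latter is exchangeable. So, given $S_r$, the masses are Dirichlet with all parameters $\frac12$. The components grow independently of each other and of the masses. Dividing by the terminal masses gives $\mathfrak m$.

Given $\cT$, two terms of $\mathcal I(g)$ are orthogonal unless their embeddings differ by an automorphism of the pattern. So $\|\mathcal I(g)\|_2$ is a constant times the $L^2(\mathfrak m)$ norm of the signed average of $g$ over these automorphisms. The spanning property follows from the Walsh expansion in the signs.

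Formula~\eqref{eq:Q} defines a sub-Markov kernel, being a limit of such kernels. The frames that survive are among the frames present at step $m$. So stationarity and Fatou's lemma give $\mathfrak mQ_t\le\mathfrak m$, and $Q_t$ is a contraction on $L^2(\mathfrak m)$. It therefore suffices to prove the last claim for $g$ as in Proposition~\ref{prop:frame}, with $\psi$ supported away from the boundary.

For such $g$, the analogue of $\mathcal I(g)$ in $S_n$ has boundedly many nonzero terms and converges to $\mathcal I(g)$. At step $m$, a term has conditional mean zero if $\xi(V)$ contains a new branch point. Otherwise its frame has been alive since step $0$. Now apply Proposition~\ref{prop:frame} to the frames contained in $S_k$, Lemma~\ref{lem:tail} to the rest, and Proposition~\ref{prop:kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Consider first one component. The growth rule reverses uniform deletion. So $\mathsf U$ is the adjoint of the map that averages a function of $(d-1)$-samples over the deletions from a $d$-sample. Hence the constants, and the functions $q_\varphi$ with $\mathsf U\varphi=0$, span all the functions $q$. The span is an algebra that generates the $\sigma$-field of the component, so it is dense in $L^2$. If $\varphi$ has degree $d$ and $\mathsf U\varphi=0$, then
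\[
\mathsf D_aq_\varphi=e^{-d(d-1+\theta)a}q_\varphi.
\]
We give the constants degree $d=0$.

For a terminal component, the numbers of shapes with $1,2,3,4,5,\ldots$ leaves are $1,1,1,2,3,\ldots$, and they increase strictly from then on. So a nonzero $\varphi$ with $\mathsf U\varphi=0$ exists exactly when $d\ge4$. The function $q_\varphi$ is then nonzero as well. Indeed, by Lemma~\ref{lem:comm}, its conditional mean given the first $d$ leaves is $\varphi$ times $\prod_{n>d}(1-\lambda_d/\lambda_n)>0$. The empty frame thus diagonalizes $P_t$ on $L^2(\sigma(\cT))$, with rates $0$ and $\lambda_d$, $d\ge4$.

Now fix a pattern, and choose such a function $q_i$ of degree $d_i$ for each component. By~\eqref{eq:Q}, the operator $Q_t$ acts on $f(x)\prod_iq_i$ through the Feynman--Kac semigroup of
\[
\mathcal L=\mathcal G-\sum_i\frac{d_i(d_i-1+\theta_i)}{x_i},
\]
killed at $\zeta$. Put $\rho_i=\frac32$ if $i$ is terminal and $d_i=0$, and put $\rho_i=d_i$ otherwise. Let $\nu=\rho+\mathbf j$, where $\mathbf j$ is a vector of nonnegative integers. By~\eqref{eq:WF},
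\[
\mathcal Lx^\nu=-\lambda_{|\nu|}x^\nu+\sum_i\big[\nu_i(\nu_i-1+\theta_i)-d_i(d_i-1+\theta_i)\big]\frac{x^\nu}{x_i}.
\]
The bracket vanishes when $j_i=0$. So $\mathcal L$ is triangular on $x^\rho$ times the polynomials on the simplex, with distinct eigenvalues in distinct degrees. This space therefore has a basis of eigenfunctions $f$, with rates $\lambda_k$ for $k=|\rho|,|\rho|+1,\dots$. The space is dense in $L^2(\prod_ix_i^{\theta_i-1}dx)$.

Each such $f$ vanishes when a coordinate with $\rho_i>0$ does. At that moment the process is killed, or the Feynman--Kac factor becomes zero. It\^o's formula up to this time gives $Q_tg=e^{-\lambda_kt}g$ for $g=f\prod_iq_i$. By Lemma~\ref{lem:chaos}, the nonzero functions $\mathcal I(g)$ complete the system of eigenfunctions of the self-adjoint operator $P_t$. Each $k$ arises from finitely many patterns and degrees, so the multiplicities are finite.

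It remains to find the values of $k$. Every pattern has two sibling leaves, and their parent lies in $V$. If one of them has $d_i\ge4$, then $k\ge\frac{11}2$. Otherwise, exchanging them fixes $x^\rho\prod_iq_i$ and reverses the sign. Then $\mathcal I(g)\ne0$ requires $k\ge|\rho|+1\ge4$. If in addition $k$ is not an integer, there is a third terminal component with $\rho_i=\frac32$, so again $k\ge\frac{11}2$.

Conversely, take the pattern with two leaves, terminal degrees $0$ and $d\ge4$, edge degree $0$, and $f=x^\rho$. The exchange maps $g$ to a function orthogonal to it, so $\mathcal I(g)\ne0$. This gives $k=d+\frac32$ for every $d\ge4$.
\end{proof}

\end{document}
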